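\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\def\eps{\varepsilon}
\def\cM{\mathcal{M}}
\def\cG{\mathcal{G}}
\def\cD{\mathcal{D}}
\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}
\def\cH{\mathcal{H}}
\def\cO{\mathcal{O}}
\def\sE{\mathsf{E}}
\def\sP{\mathsf{P}}
\def\R{\mathbb{R}}

\begin{document}

\title{Motion in a Random Array of Scatterers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Lorentz gas in $\R^d$, $d\geq 3$, whose scatterers are unit balls centered at the points of a stationary ergodic process. If the gaps between the balls are bounded below and the free paths are bounded above, we show that the diffusively rescaled trajectory converges to a non-degenerate Brownian motion. The density is fixed, and neither periodicity nor mixing is assumed.
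\end{abstract}

\section{Introduction}

Let $\omega$ be a random discrete subset of $\R^d$, and let a ball of radius one be centered at each of its points. A particle with position $X(t)$ moves along straight lines with unit speed. When it meets the ball centered at $q$ at a point $y$, its velocity changes by the rule
\begin{equation}\label{law}
\dot X(t+)=\dot X(t-)-2\langle \dot X(t-),y-q\rangle (y-q).
\end{equation}
This is the random Lorentz gas. Our hypotheses on $\omega$ are given in Section~\ref{sca}.

Our subject is the behavior of $X(t)$ for large $t$. Collisions magnify small differences in the initial data, so one expects the velocity to be forgotten quickly and $X(Lt)/\sqrt L$ to approach a Brownian motion. The difficulty is that the medium is frozen. The particle returns to balls that it has already met, and there is no periodicity to reduce the motion to a compact phase space. We shall prove the convergence when the balls are separated and the horizon is finite. The statement is in Section~\ref{mr}.

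We recall what is known. For periodic scatterers in the plane with finite horizon, the invariance principle is due to Bunimovich and Sinai \cite{BS}. Dolgopyat, Sz\'asz and Varj\'u \cite{DSV} extended it to local perturbations of such arrays. In higher dimensions, the periodic case was treated by Chernov \cite{Ch} and by B\'alint and T\'oth \cite{BT} under unverified assumptions on the singularities. For periodic balls in dimension three it was settled recently in \cite{3D}.

For Poisson scatterers, Gallavotti \cite{Ga}, Spohn \cite{Sp}, and Boldrighini, Bunimovich and Sinai \cite{BBS} derived the linear Boltzmann equation in the low density limit. Lutsko and T\'oth \cite{LT} obtained Brownian motion when the time grows and the density decreases together; see also \cite{MW}.

At fixed density, there are results on recurrence and ergodicity of random arrays with finite horizon \cite{Le,SLDC}, and Aimino and Liverani \cite{AL} studied a related class of deterministic walks. Diffusion has remained open. The survey \cite[Section 5.6.3]{DL} records no result on it for arrays that differ from a periodic one throughout space.

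In contrast with these works, we keep the density fixed and allow any stationary ergodic law. One step of our argument loosely resembles the method of Dolgopyat and Koralov \cite{DK}. They exchange a frozen random force field for an independent copy at stopping times. The true and the modified motion agree forever unless one of a sequence of adverse events occurs. The probabilities of these events are summable because the logarithm of the speed behaves like a random walk with positive drift.

Our particle does not accelerate, so the medium cannot be exchanged. We exchange the \emph{past of the trajectory} instead. The adverse events are near tangencies, at which the two trajectories could part. The quantity whose logarithm has a positive drift is the width of a wave front. The exchange leads to a Poincar\'e inequality that holds uniformly in $\omega$, and this gives the limit theorem.

Several ideas are borrowed. Growth lemmas and the coupling of fronts come from \cite{Yo,CD}. Lemma~\ref{let} is a version of the local ergodic theorem of Sinai and Chernov \cite{SC,BCST}. Formula (\ref{hill}) is a form of Hill's formula \cite{BoT}. Section~\ref{conv} follows the resolvent method of Kipnis and Varadhan \cite{KV}, in the spirit of its use for doubly stochastic walks \cite{KT}. We prove the billiard estimates that we need, since the published ones concern compact tables. In particular, no assumption on the complexity of singularities is made.

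\section{The Scatterers}\label{sca}

Fix $0<\kappa<1/2$ and $H>1$. A set $\omega\subset\R^d$ is called \emph{admissible} if
\begin{enumerate}
\item[(H1)] distinct points of $\omega$ are at distance at least $2+\kappa$;
\item[(H2)] every segment of length $H$ comes within $1-\kappa$ of a point of $\omega$.
\end{enumerate}
We assume that $\omega$ is a random admissible set whose law $\mathrm P$ is invariant and ergodic under the translations of $\R^d$.

Such laws exist in every dimension. On a torus of large side $H$, take a Poisson sample of small intensity and erase the points that have a neighbor within distance $3$. A given segment of length $H/2$ stays at distance $1/4$ from the remaining points with probability at most $e^{-cH}$, and polynomially many segments suffice to check (H2). This gives a periodic admissible set. One can now displace all its points by small independent amounts, insert further balls at random where there is room, and apply a uniform shift. The theorem does not require a periodic skeleton of this kind.

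The constants $c,C>0$ and $\beta\in(0,1)$ depend only on $d,\kappa,H$ and may change from line to line. Further dependence is shown by a subscript.

\section{Formulation of the Main Result}\label{mr}

The Liouville measure is the Lebesgue measure on pairs $(x,v)$, with $x$ outside the balls and $|v|=1$. We ignore the null set of trajectories that are tangent to a ball.

\begin{theorem}\label{t1}
Let $d\geq3$ and let $\omega$ be a stationary ergodic admissible set. There is a Brownian motion $\overline X$ with a non-random positive definite covariance matrix for which the following holds. Suppose that, given $\omega$, the law of $(X(0),\dot X(0))$ is absolutely continuous with respect to the Liouville measure. Then, for every bounded continuous function $\Phi$ on $C([0,\infty),\R^d)$,
\[
\mathrm E\left(\Phi\big(X(L\,\cdot)/\sqrt L\big)\,\big|\,\omega\right)\longrightarrow \mathrm E\,\Phi(\overline X)
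\quad\text{in probability as } L\to\infty .
\]
\end{theorem}

By stationarity, the theorem implies the annealed invariance principle in its usual form.

\begin{corollary}
Condition $\omega$ on the origin being outside the balls. Let $X(0)=0$ and let $\dot X(0)$ be uniform on the sphere. Then $X(Lt)/\sqrt L$ converges in distribution to $\overline X(t)$.
\end{corollary}

\noindent{\bf Remark.} Periodic arrays are included, but the point of the theorem is the non-periodic case. We do not prove convergence for almost every $\omega$. Poisson scatterers, which violate both (H1) and (H2), are not covered.

\section{Auxiliary Processes}

Until Section~\ref{conv}, $\omega$ is an arbitrary fixed admissible set.

\subsection{Time Discretization}

Let $\cO$ be the set of points at distance greater than $\kappa/4$ from all the balls. It is connected. For $q\in\omega$, let $\cM_q$ consist of the phase points $z=(x,v)$ with $|x-q|=1+\kappa/3$ that have just been reflected by the ball at $q$. Let $T$ be the return map to $\cM=\bigcup_q\cM_q$. It preserves the flux $\mu$ of the Liouville measure, which we normalize by $\mu(\cM_q)=1$. By time reversal,
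\begin{equation}\label{rev}
\mu(\cM_q\cap T^{-1}\cM_{q'})=\mu(\cM_{q'}\cap T^{-1}\cM_{q}).
\end{equation}

For a phase point $z$, let $q_1,q_2,\dots$ be the centers of the balls that it hits. This is its \emph{forward itinerary}. The backward itinerary is $q_0,q_{-1},\dots$. Let $y_i$ be the collision points and $u_i$ the outgoing velocities, and put
\[
\ell_i=|y_{i+1}-y_i|\in[\kappa,H],\qquad \alpha_i=\langle u_i,y_i-q_i\rangle\in(0,1].
\]
Thus $u_i-u_{i-1}=2\alpha_i(y_i-q_i)$. Flight number $j$ is the segment ending at $y_{j+1}$, and flight number $0$ starts at $z$. Even if $z\notin\cM$, we write $T^jz$ for the point of $\cM_{q_j}$ that follows the $j$-th collision.

\subsection{Predictions Based on a Finite Past}

An \emph{observable} is a function of the form
\begin{equation}\label{obs}
U=\sum_{k\geq0}a(q_k)\prod_{0\le j<k}b(q_j),\qquad\text{so that}\quad U=a(q_0)+b(q_0)\,U\circ T.
\end{equation}
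Here $a$ and $b$ are functions on $\omega$, $a$ grows at most linearly, and $0\leq b\leq 1-\lambda$ for some $\lambda>0$.

Let $\cG^n$ be the $\sigma$-algebra on $\cM$ generated by $y_{-n},q_{-n},\dots,q_0$. Its atoms are pieces of waves emitted $n$ collisions ago from a point. Put
\[
h_n=\mathrm E_\mu(U|\cG^n),\qquad \overline U(q)=\int_{\cM_q}U\,d\mu,\qquad
e_n(q)=\int_{\cM_q}(h_{n+1}\circ T-h_n)^2d\mu .
\]
The next lemma says that the prediction $h_n$ depends on the past mainly through the present position. Let $R=2H+4$.

\begin{lemma}\label{main}
There are $C$ and $\beta_*<1$, depending only on $d,\kappa,H$, such that for every observable, every $n\ge 0$, and all $q,q'\in\omega$ with $|q-q'|\leq R$,
\[
\Big(\int_{\cM_{q'}}|h_n-\overline U(q)|^{3/2}d\mu\Big)^{4/3}\leq C\,\cD_n(q),
\]
where
\[
\cD_n(q)=\sum_{j\geq0}\sum_{q''\in\omega}\beta_*^{\,j+|q''-q|}e_{n+j}(q'').
\]
\end{lemma}

Section~\ref{pre} contains estimates on wave fronts. Lemma~\ref{main} is proved in Section~\ref{long}, and Theorem~\ref{t1} is deduced from it in Section~\ref{conv}.

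\section{Preliminaries}\label{pre}

\subsection{Trajectories with the Same Itinerary}

By (H2), the velocity changes by a total of at least $\kappa/H$ along any piece of trajectory of length $H$. Hence there are $N_*$ and $\alpha_*>0$ such that
\begin{equation}\label{turn}
\text{among any $N_*$ consecutive collisions, one has }\alpha_i\geq\alpha_*.
\end{equation}

\begin{lemma}\label{itin}
There is $\gamma<1$ with the following property. If two trajectories hit the same balls $q_1,\dots,q_n$, then their phase points at the $i$-th collision differ by at most $C\gamma^{\min(i,n-i)}$. If their initial data satisfy $\langle v-v',x-x'\rangle\geq0$, the bound is $C\gamma^{n-i}$, and they can pass through a common point on flight $n$ only if they coincide.
\end{lemma}

\proof Let $Q_i=\langle u_{i-1}-u'_{i-1},y_i-y_i'\rangle$. By (\ref{law}),
\[
Q_{i+1}-Q_i=(\alpha_i+\alpha_i')|y_i-y_i'|^2+\tfrac12(\ell_i+\ell_i')|u_i-u_i'|^2 .
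\]
The number $\langle u_i-u_i',y_i-y_i'\rangle$ lies between $Q_i$ and $Q_{i+1}$. So if $\alpha_i\geq\alpha_*$, then $|Q_i|+|Q_{i+1}|\leq C(Q_{i+1}-Q_i)$. By (\ref{turn}), the bounded increasing sequence $Q_i$ grows geometrically where it is positive and decays geometrically where it is negative.

This gives the stated bounds for all $u_i-u_i'$, and for $y_i-y_i'$ when $\alpha_i\geq\alpha_*$. The point where a line enters a ball is a H\"older function of the line. Using this at most $N_*$ times, and increasing $\gamma$, we get the bounds for all $i$.

Under the extra hypothesis all $Q_i$ are non-negative. At a common point the form $\langle v-v',x-x'\rangle$ vanishes, so all its increments vanish. \qed

\subsection{Fronts}

Consider a family of rays normal to a convex hypersurface with curvature operator $B\geq0$. In a flight of length $t$, transversal vectors are multiplied by $I+tB$, and $B$ becomes $B(I+tB)^{-1}\leq 1/t$. At a collision they are mapped isometrically, and $B$ receives an additional term with eigenvalues $2/\alpha$ (once) and $2\alpha$ ($d-2$ times). By (\ref{turn}), after increasing $\gamma$,
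\begin{equation}\label{exp}
\text{transversal vectors grow at least by the factor $c\gamma^{-n}$ in $n$ collisions.}
\end{equation}
We view $B$ as a $d\times d$ matrix vanishing on the velocity. Lemmas~\ref{curv} and~\ref{front} below are proved in the Appendix.

\begin{lemma}\label{curv}
There is $A\geq1$ such that the following holds. Let two trajectories with the same first $n$ collisions carry families of rays with bounded curvatures $B_i,B_i'\geq0$ at their $i$-th points in $\cM$. Let $\delta_i$ be the distance between these points, and $\hat\alpha_i=\min(\alpha_{i+1},\alpha'_{i+1})$. Then
\[
\|B_n-B_n'\|\leq C\gamma^n\|B_0-B_0'\|+C\sum_{i<n}\gamma^{n-i}\hat\alpha_i^{-A}\delta_i .
\]
The factors $J_i,J_i'$ by which the families expand area from $\cM_{q_i}$ to $\cM_{q_{i+1}}$ satisfy
\[
|\log J_i-\log J_i'|\leq C\hat\alpha_i^{-A}(\delta_i+\|B_i-B_i'\|).
\]
\end{lemma}

Fix $\theta<1$ with $\gamma\theta^{-3A}<1$. The \emph{margin} $m_j(z)$ is the least of the numbers $\kappa/5$, $\alpha_{j+1}^2$, and the distance from flight $j$ to the balls that it does not touch. Put
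\[
r^+(z)=\inf_{j\geq0}\theta^{-j}m_j(z),\qquad r^-(x,v)=r^+(x,-v).
\]

All discs below have dimension $d-1$, radius at most $\kappa/20$, and center in $\cO$. Rays cross them at an angle at least $\pi/3$.

An \emph{initial front} is a family of rays issued from a disc of radius $r_0$, with a probability density $\varrho_0$. The tangential part of the velocity is $\nabla S$, where
\[
\|S\|_{C^3}\leq C_0,\qquad \nabla^2S\geq 1/C_0,\qquad |\nabla\log\varrho_0|\leq C_0/r_0 .
\]
The constant $C_0$ is chosen to allow point sources at distance between $\kappa/20$ and $H$, and the tangent families in Lemma~\ref{let}. Using $S(x)=|x|^2/2+\langle p,x\rangle$, we see that the flux through a small disc is locally a mixture of initial fronts.

A \emph{front of radius $r$} is a family $W$ of trajectories with the following properties. They start on an initial front and hit the same $n\geq0$ balls, with
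\[
r_0\geq r\theta^n,\qquad \alpha_i^2\geq r\theta^{n-i}\quad(1\le i\le n).
\]
They then cross a disc of radius $r$, one through each point. We identify $W$ with the set of phase points on this disc, and count later collisions from there. The normalized transported measure is denoted by $\mu_W$.

A \emph{virtual} trajectory is reflected by a prescribed sequence of balls and ignores the others. The proof of Lemma~\ref{itin} shows that its last assertion holds for virtual trajectories too.

\begin{lemma}\label{front}
(a) On a front of radius $r$, the density satisfies $|\nabla\log\varrho|\leq C/r$. The transversal curvature lies between $c$ and $C$, and has Lipschitz constant $C_r$.

(b) There is $c_1>0$ such that the following holds. Let $z\in W$ be at distance at least $\rho\theta^n$ from the boundary, let $\rho\le1$, and let the next $n$ collisions of $z$ satisfy $\alpha_i^2\geq\rho\theta^{n-i}$. Let $x$ be a point of flight $n$ at distance at least $\kappa/5$ from the balls. Then the disc of radius $c_1\rho$ orthogonal to the flight at $x$ is crossed by virtual trajectories from $W$ with the same $n$ reflections. They satisfy the conditions on a front and the conclusions of (a). Flight $i$ of the one through $x'$ lies on a line within $C\gamma^{n-i}|x-x'|$ of the corresponding line for $z$.
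\end{lemma}

For $z\in W$ define
\[
\rho_0(z)={\rm dist}(z,\partial W),\qquad \rho_{n+1}(z)=\min\big(\rho_n(z)/\theta,\ m_n(z)\big).
\]
Apply (b) with $\rho=\rho_n(z)$ at the point $T^nz$. If $c_1$ is small, the margins change too little for another ball to be met, so the virtual trajectories are true ones. We obtain a front $W_n(z)$ of radius $c_1\rho_n(z)$. On it, $\rho_n$ varies at most by a factor of two, and the density and any product of the $\alpha_i$ with $1\le i\le n$ vary by bounded factors. Fubini's theorem therefore gives, for every $F\geq0$,
\begin{equation}\label{cov}
\int F\,d\mu_W\leq C\int\Big(\int F\,d\mu_{W_n(z)}\Big)d\mu_W(z).
\end{equation}
The function $\rho_k$ of the front $W_n(z)$ does not exceed the function $\rho_{n+k}$ of $W$.

Call $z$ \emph{$(n,r)$-wide} if it is the center of a front of radius $r$ in the wave emitted from $y_{-n}$. The same argument shows that, for some $c_2\in(0,1)$, every $z$ is $(n,c_2r^-(z))$-wide for all $n$.

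\subsection{Growth of Fronts}

\begin{lemma}\label{one}
Let $W$ be a front of radius $r$, and fix a sequence of $j\geq0$ balls. Consider the points that hit these balls with $\alpha_i^2\geq r\theta^{-i}$, $1\le i\leq j$, and have $m_j\leq\eps r\theta^{-j}$. Their $\mu_W$-measure is at most $C\eps^{1/3}$.
\end{lemma}

\proof We may assume that $\eps$ is small and discard the points with $\rho_0<\eps^{1/3}r$. Put $\rho=\eps^{1/3}r\theta^{-j}$ and $\eta=\eps r\theta^{-j}$. For each remaining point, the line of flight $j$ passes at a distance in $[1-\eta,1+\eta]$ from one of a bounded number of centers $q$. Fix $q$.

By Lemma~\ref{front}(b), these points are covered by virtual fronts of radius $c_1\rho$ placed at the start of flight $j$. Choosing their centers $c\rho$-separated, we make the overlap bounded. The corresponding subsets of $W$ also have bounded overlap, since a virtual trajectory is determined by either of its ends. It suffices to show that such rays make up a fraction at most $C(\eta/\rho)^{1/2}$ of each virtual front.

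The map $(x,t)\mapsto x+tu(x)$, $0\le t\le H+3$, is injective on this front, has Jacobian at least $c$, and takes values within $C\rho$ of the central ray. Each ray in question spends time at least $\sqrt\eta$ in the shell $\big||x-q|-1\big|\leq2\eta$. The part of this shell within $C\rho$ of the central ray has volume at most $C\eta\rho^{d-2}\sqrt\rho$. So these rays occupy an area at most $C(\eta/\rho)^{1/2}\rho^{d-1}$. \qed

\medskip
The following lemma expresses the positive drift of $\log\rho_n$. A small front may split into exponentially many pieces. We show that most of its mass lies in pieces with boundedly many near-grazing episodes, and use a fractional moment to discard the rest.

\begin{lemma}\label{grow}
For every front $W$ of radius $r$ and every $n\ge0$,
\[
\int\rho_n^{-1/8}d\mu_W\leq C(1+\beta^nr^{-1/8}).
\]
\end{lemma}

\proof Lemma~\ref{one} with $j=0$, together with (\ref{cov}), gives
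\begin{equation}\label{crude}
\int\rho_n^{-1/4}d\mu_W\leq C^{n+1}r^{-1/4}.
\end{equation}
Fix $N$, and let $r$ be small depending on $N$.

(I) The $i$-th collision and the flight to $\cM$ expand area by at least $c/\alpha_i$. So the density of the image of $\mu_W$ on the spheres carrying $\cM$, after $N$ collisions, is at most $C^Nr^{1-d}\alpha_1\cdots\alpha_N$. There are at most $C^N$ itineraries, and for each the image projects injectively to one sphere. Hence $\int(\alpha_1\cdots\alpha_N)^{-1}d\mu_W\leq C^Nr^{1-d}$. The set $Z=\{\alpha_1\cdots\alpha_N<r^d\}$ therefore satisfies
\begin{equation}\label{vol}
\mu_W(Z)\leq C^Nr .
\end{equation}

(II) Let $W'$ be a front of radius $r'\leq r\theta^{-N}$, let $1\leq j\leq N$, and let $E\subset W'$ be the set where $\alpha_1\cdots\alpha_{j-1}\geq r^{1/5}$. We claim that all points of $E$ have the same first $j-1$ collisions.

While two of them hit the same balls, the distance between their lines is multiplied by at most $C/\alpha_i$ at the $i$-th collision. So it stays below $C^Nr^{4/5}$. If they first differed at a collision $i<j$, one would hit a ball that the other passes. For that one $\alpha_i^2\leq C^Nr^{4/5}$, contrary to $\alpha_i\geq r^{1/5}$.

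Thus Lemma~\ref{one} applies on $E$ to each of $m_0,\dots,m_{j-1}$, with a single sequence of balls. Since $\theta^j\rho_j=\min(\rho_0,\min_{i<j}\theta^{i+1}m_i)$, we get
\begin{equation}\label{seg}
\int_E(\theta^j\rho_j)^{-1/4}d\mu_{W'}\leq CN(r')^{-1/4}.
\end{equation}

(III) For $z\notin Z$, a greedy choice gives $0=j_0<j_1<\dots<j_k=N$ with $k\leq10d+1$ and
\[
\prod_{j_{l-1}<i<j_l}\alpha_i\geq r^{1/10},\qquad l=1,\dots,k.
\]
Fix such a sequence. Apply (\ref{cov}) at $j_1,\dots,j_{k-1}$ in turn, and (\ref{seg}) to each block. Each use of (\ref{cov}) changes one product by a bounded factor, which the passage from $r^{1/10}$ to $r^{1/5}$ allows for. Summing over the sequences, we obtain
\[
\int_{W\setminus Z}(\theta^N\rho_N)^{-1/4}d\mu_W\leq (CN^2)^{10d+1}r^{-1/4}.
\]
Combining this with (\ref{crude}) and (\ref{vol}) by the Cauchy--Schwarz inequality,
\[
\int\rho_N^{-1/8}d\mu_W\leq\big(CN^{10d+1}\theta^{N/8}+C^Nr^{1/2}\big)r^{-1/8}.
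\]
So for each $\eps>0$ there is $N$ such that the left-hand side is at most $\eps r^{-1/8}+C_\eps$ for all $r$; for $r$ bounded below we use (\ref{crude}). If $\eps$ is small, (\ref{cov}) now gives
\[
\int\rho_{n+N}^{-1/8}d\mu_W\leq\frac12\int\rho_n^{-1/8}d\mu_W+C.
\]
Together with (\ref{crude}), this proves the lemma. \qed

\medskip
Since $m_n\geq\rho_{n+1}$, it follows that
\begin{equation}\label{marg}
\mu_W(m_n\leq\eta)\leq C\eta^{1/8}(1+\beta^nr^{-1/8}),\qquad \mu_W(r^+\leq\eta)\leq C(\eta/r)^{1/8}.
\end{equation}
Let $G_r=\{z\in\cM:\ r^+(z)>r,\ r^-(z)>r\}$. The measure $\mu$ on $\cM_q$ is dominated by a mixture of initial fronts of fixed radius. Any probability $\nu\ll\mu$ is approximated in total variation by mixtures of initial fronts with a common small radius. Summing (\ref{marg}) over the flights, in both directions of time, we get
\begin{equation}\label{Gr}
\sup_{j\in\mathbb Z}\mu(\cM_q\setminus T^{-j}G_r)\leq Cr^{1/8},\qquad
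\limsup_{j\to\pm\infty}\nu(T^jz\notin G_r)\leq Cr^{1/8}.
\end{equation}
The constant in the second bound does not depend on $\nu$.

\section{Long Time Behavior of Fronts}\label{long}

In Section~\ref{exch} we show that nearby fronts share a part of their futures. In Sections~\ref{cross} and~\ref{net} we connect distant fronts by chains of such exchanges.

\subsection{Exchanging the Past}\label{exch}

\begin{lemma}\label{hol}
There is $\eps_0>0$ such that the following holds. Let $W,W'$ be fronts of radius $r$. Let $K$ be the set of $z\in W$ that have $r^+(z)\geq r$ and lie within $\eps_0r$ of the central phase points of both fronts. Each $z\in K$ has a unique partner $\pi z\in W'$ with the same forward itinerary, and
\[
|m_j(\pi z)-m_j(z)|\leq r\theta^j/2\quad\text{for all } j .
\]
The map $\pi$ multiplies area by a factor $J(z)$ with $|\log J|\leq C_r$. If $z_1,z_2\in K$ have the same first $2k$ collisions, then $|J(z_1)-J(z_2)|\leq C_r\beta^k$.
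\end{lemma}

\proof Emit a wave backwards from the position of $T^Nz$. By Lemma~\ref{front}(b), it returns to $z$ as a front of radius $cr$. On the disc of $W'$, add its phase function to that of $W'$. The sum has Hessian at least $c$, and its gradient on the ray of $z$ is $O(\eps_0r)$. So it has a critical point within $C\eps_0r$ of that ray.

This is a point $\pi_Nz\in W'$ which has the same $N$ collisions as $z$ and then reaches the position of $T^Nz$. Its flight $j$ is within $C\eps_0r\gamma^j$ of that of $z$. For small $\eps_0$ this gives the bound on the margins.

By Lemma~\ref{itin}, $\pi_N$ is injective and converges uniformly to the required map $\pi$. Near each point of $K$ it is smooth, with Jacobian $\prod_{i<N}J_i/J_i'$. The margins on flight $i$ are at least $r\theta^i/2$. By Lemma~\ref{curv} and the choice of $\theta$, the $i$-th factor has logarithm at most $C_r\beta^i$ in absolute value.

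Suppose that two points of one front have the same first $2k$ collisions. They are within $C\gamma^k$ of each other up to collision $k$, and their initial curvatures differ by at most $C_r\gamma^k$. By Lemma~\ref{curv}, their factors $J_i$ with $i<k$ agree up to a total relative error $C_r\beta^k$. Hence the Jacobians of $\pi_N$ converge uniformly to a function $J$ with the stated properties.

For compact $K'\subset K$, every neighborhood of $\pi K'$ contains $\pi_NK'$ for large $N$. So the area of $\pi K'$ is at least $\int_{K'}J$. The same argument with $W$ and $W'$ exchanged gives the opposite inequality. \qed

\begin{corollary}\label{ac}
For all $r,\eps>0$ there is $\eps'>0$ such that the following holds. Let $W$ be a front of radius at least $r$, and let $E$ be a set of forward itineraries. If the points with itinerary in $E$ that leave the balls within distance $H+3$ of $W$ have $\mu$-measure at most $\eps'$, then $\mu_W(E)\leq\eps$.
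\end{corollary}

\proof By (\ref{marg}), for small $\eta$ we may discard the points with $r^+\leq\eta$ or $\rho_0\leq2\eta$. Cover the rest by discs of radius $c\eps_0\eta$. Near each disc, write the flux as a mixture of initial fronts of radius $\eta$. Apply Lemma~\ref{hol} to each of them and integrate. This bounds the remaining measure by $C_{\eta}\eps'$. \qed

\begin{lemma}\label{link}
There is $\eps_1>0$ such that the following holds for all $\beta_*$ close enough to one. Let $r,\tau>0$ and let $p$ be a phase point. Suppose that the points $z\in\cM_q$ with $|z-p|<\eps_1r$ and $r^+(z)>r$ have measure at least $\tau$. Then for each observable there is a number $U_p$ such that, for all $n$,
\[
\int|h_n-U_p|^2d\mu\leq C_{r,\tau}\cD_n(q).
\]
The integral is over the $(n,r)$-wide points of $\cM_q$ within $\eps_1r$ of $p$.
\end{lemma}

\proof In this proof $C$ may depend on $r$ and $\tau$. We take $\eps_1$ to be a small multiple of $\eps_0$.

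By Fubini's theorem there is an initial front $W_0$ of radius $r$, centered near $p$, on which the points with $|z-p|<2\eps_1r$ and $r^+>r$ have measure at least $1/C$. Let $\psi\in[0,1]$ be a Lipschitz function of $z$ and $\min(r^+(z),r)$. We take it equal to one at those points, and zero if $|z-p|>3\eps_1r$ or $r^+\leq r/2$. Let $\nu$ be the law of the forward itinerary under $\psi\mu_{W_0}$, normalized. Put $U_p=\int U\,d\nu$, with $q_0=q$.

Consider an atom of $\cG^n$, with conditional measure $P$, that meets the domain of integration. Let $W$ be a front of radius $r$ around one such point, and put $s=P(W)$. By Lemma~\ref{itin}, $W$ contains all points of the atom within $\eps_1r$ of $p$. By Lemma~\ref{hol}, $\nu$ is the law of the forward itinerary under $\xi\mu_W=s^{-1}\xi P$, for a function $0\leq\xi\leq C$ supported in the central part of $W$.

We claim that there are functions $\xi_k$ of $q_1,\dots,q_k$ with
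\begin{equation}\label{appr}
\int|\xi-\xi_k|^2dP\leq Cs\beta^k .
\end{equation}
For bounded $k$ take $\xi_k=0$. For large $k$, call $z\in W$ exceptional if $m_j(z)\leq2r\theta^j$ for some $j>k$. By (\ref{marg}), such points have $\mu_W$-measure at most $C\beta^k$.

Let $z_1,z_2$ be non-exceptional points with the same first $2k$ collisions, and let $\xi(z_1)>0$. Their first $k+1$ margins differ by at most $C\gamma^k$, so $z_2$ also has a partner in $W_0$. At both partners, $\min(r^+,r)$ is determined by the first $k+1$ margins. Thus $|\xi(z_1)-\xi(z_2)|\leq C\beta^k$ by Lemmas~\ref{itin} and~\ref{hol}.

On each set of the atom with given $q_1,\dots,q_{2k}$, let $\xi_{2k}$ be the value of $\xi$ at a non-exceptional point where $\xi>0$, or zero if there is none. By Lemma~\ref{itin}, $\xi_{2k}$ vanishes outside $W$. This proves (\ref{appr}).

Let $\Delta_k$ be the $k$-th martingale difference of $U$ under $P$ as $q_1,q_2,\dots$ are revealed. It is orthogonal to $\xi_{k-1}$. Hence
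\[
|U_p-h_n|^2=\Big|\sum_{k\geq1}s^{-1}\int(\xi-\xi_{k-1})\Delta_k\,dP\Big|^2\leq\frac Cs\sum_{k\geq1}\beta^k\int\Delta_k^2\,dP .
\]
By (\ref{obs}), $\int\Delta_k^2\,dP\leq\int(h_{n+k}\circ T^k-h_{n+k-1}\circ T^{k-1})^2dP$. The domain of integration has $P$-measure at most $s$, which cancels the factor $1/s$. It remains to integrate over the atoms and use the invariance of $\mu$. \qed

\subsection{Crossing the Singularities}\label{cross}

\begin{lemma}\label{let}
Let $\phi$ be a function on the phase space with values $0$ and $1$. Suppose that it coincides almost everywhere with a function $\phi^+$ of the forward itinerary, and also with a function $\phi^-$ of the backward itinerary. Then $\phi$ is almost everywhere constant.
\end{lemma}

\proof It suffices to work in a small ball $\Delta$ of the connected space $\cO\times S^{d-1}$. Let $\phi_n^\pm$ be functions of the first $n$ terms of the two itineraries that converge to $\phi^\pm$ locally in measure. For a large constant $C_1$ and small $\delta$, put
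\[
\Lambda^\pm=\{z\in\Delta:\ r^\pm(z)\leq C_1\delta\}.
\]

(I) For almost all pairs with $|z-z'|\leq\delta$, $z\notin\Lambda^-$ and $z'\notin\Lambda^+$, we have $\phi(z)=\phi(z')$.

Indeed, $z$ is the center of a front $W$ of radius $c_2C_1\delta$ in the wave emitted from $y_{-n}$, and $\phi_n^-$ is constant on $W$. Write the flux near $z$ as a mixture of initial fronts and apply Lemma~\ref{hol}. The admissible $z'$ with $\phi^+(z')\neq\phi_n^-(z)$ then have measure at most $C_\delta\,\mu_W(\phi^+\neq\phi^-_n)$. Integrate over $z$, using the bounded distortion on $W$. The result is at most $C_\delta$ times the measure of $\{\phi^+\neq\phi_n^-\}$ near $\Delta$, which tends to zero as $n\to\infty$.

(II) For each $\eps>0$ there are $n$ and $\eta$ such that, for all small $\delta$,
\begin{equation}\label{layer}
|\Lambda^-\cap E|\leq\eps\delta,\qquad\text{where}\quad E=\{r^+\leq\eta\}\cup\{\phi^+\neq\phi_n^+\}.
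\end{equation}

If $z\in\Lambda^-$, then for some $j\ge0$ its $j$-th backward flight lies on a line at distance $t$ from a center $q$, with $|t-1|\leq C\delta\theta^j$. Here $q$ is within $C(j+1)$ of $\Delta$. The directed lines at distance $t$ from $q$ form the unit tangent bundle of a sphere of radius $t$. The measure on lines is $t^{d-2}dt$ times the invariant measure on this bundle.

Fix a pole on this sphere. Take the tangent vectors that point away from the pole along great circles, at angular distances between $\pi/6$ and $\pi/3$. The corresponding rays form a smooth strictly convex wave away from the sphere: its principal curvatures at distance $l$ along a ray are $1/l$ and $\cos s/(t\sin s+l\cos s)$, where $s$ is the angular distance. At distance $1+\kappa/3$ from $q$ this wave is covered by boundedly many initial fronts of fixed radius. Averaging over the pole recovers the invariant measure. Therefore
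\[
|\Lambda^-\cap E|\leq C\delta\sum_{j\geq0}\theta^j(j+1)^dp_j .
\]
Here $p_j\leq1$ is the supremum, over these fronts, of the probability that flight $j$ meets $E\cap\Delta$. For fixed $j$, (\ref{marg}) and Corollary~\ref{ac} show that $p_j\to0$ as $\eta\to0$ and $n\to\infty$. This proves (\ref{layer}). The same holds with the direction of time reversed.

(III) Consider pairs in $\Delta$ with $|z-z'|\leq\delta$ and $\phi(z)\neq\phi(z')$. Apply (I) to both orderings of the pair. Up to a null set, either both points are in $\Lambda^-$, or both are in $\Lambda^+$, or one is in $\Lambda^-\cap\Lambda^+$.

In the last case that point is in $\Lambda^-\cap E$. In the first case one of the points is in $E$: otherwise, for small $\delta$, they would have the same first $n$ collisions and the same value of $\phi$. The second case is symmetric. So these pairs have measure at most $C\eps\delta\cdot\delta^{2d-1}$.

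It follows that the mollification of $\phi$ at scale $\delta$ has gradient of $L^1$ norm at most $C\eps$ on compact subsets of $\Delta$. Let $\delta\to0$ and then $\eps\to0$. \qed

\subsection{Proof of Lemma~\ref{main}}\label{net}

Given small $r_*,\tau>0$, put $r=c_2r_*/2$ and $\delta=\eps_1r/5$. Fix a locally finite $\delta$-net in $\R^d\times S^{d-1}$ that is invariant under $\mathbb Z^d$. A point $p$ of the net is \emph{active} if
\[
\mu\{z\in G_{r_*}:|z-p|\leq\delta\}\geq\tau .
\]
By (\ref{Gr}), if $r_*$ and then $\tau$ are small, there is an active point within $\delta$ of each $\cM_q$. Points $p,p'$ of the net are \emph{$k$-linked} if, for some $|j|\leq k$,
\[
\mu\{z\in G_{r_*/2}\cap T^{-j}G_{r_*/2}:\ |z-p|<2\delta,\ |T^jz-p'|<2\delta\}\geq1/k .
\]

\begin{lemma}\label{chain}
For small $r_*$ and any $\tau>0$ there is $k$, independent of $\omega$, such that any two active points at distance at most $R+10$ are joined by a chain of at most $k$ consecutive $k$-links.
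\end{lemma}

\proof Suppose that for each $k$ there is a counterexample. After translating and passing to a subsequence, the two points $p,p'$ are fixed and the configurations converge locally to an admissible $\omega$. Identify the sets $\cM_q$ by translation. The iterates of $T$ and the individual margins converge almost everywhere. By (\ref{marg}), the functions $r^\pm$ converge in measure.

So in the limit the $2\delta$-neighborhoods of $p$ and $p'$ meet $G_{r_*/2}$ in positive measure. Moreover, any link of positive measure in the limit is a $k$-link in the $k$-th configuration for all large $k$. It suffices to join $p$ to $p'$ by such links.

Let $\mathcal A$ be the set of net points that can be joined to $p$. Let $Y$ be the set of orbits that visit $G_{r_*/2}$ within distance less than $2\delta$ of $\mathcal A$. For almost every orbit and each of its visits to $G_{r_*/2}$, all net points at distance less than $2\delta$ are in $\mathcal A$ if the orbit is in $Y$, and none is otherwise.

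For large $j$, the centers $q_1,\dots,q_{2j}$ determine $T^jz$ up to $\delta/2$, by Lemma~\ref{itin}. So they determine a net point at distance less than $2\delta$ from it. Let $\chi_j$ indicate whether that point is in $\mathcal A$. Then $\chi_j=1_Y$ almost everywhere on $T^{-j}G_{r_*/2}$.

By (\ref{Gr}), for small $r_*$ a weak limit of the $\chi_j$ differs from $1_Y$ by at most $1/4$ almost everywhere. Hence $1_Y$ is a function of the forward itinerary. In the same way it is a function of the backward itinerary. By Lemma~\ref{let}, $Y$ has full measure, so $p'\in\mathcal A$. \qed

\medskip
For $z\in\cM$, call a time $k$ \emph{good} if $T^kz$ is $(n+k,r)$-wide and within $5\delta$ of an active point. Let $\sigma_n(z)$ be the first good time.

\begin{lemma}\label{ret}
One can choose $r_*$ and $\tau$, as small as required above, so that
\[
\mu(\cM_q\cap\{\sigma_n>k\})\leq C\beta^k\quad\text{for all } \omega,q,n,k .
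\]
\end{lemma}

\proof Let $W$ be a front of radius $s$ in an atom of $\cG^n$. Let $F\subset W$ be the set where $c_1\rho_N<4r$ or $T^Nz$ is farther than $4\delta$ from all active points. We claim that for any $\eps>0$ one can choose $r_*$, then a large $N$, and then $\tau$, so that for all such fronts
\begin{equation}\label{fail}
\int_F\rho_{2N}^{-1/16}d\mu_W\leq\eps s^{-1/16}.
\end{equation}
By Lemma~\ref{grow}, the left-hand side is at most $C(1+\beta^Ns^{-1/16})\mu_W(F)^{1/2}$. This gives (\ref{fail}) when $s$ is below some $s_1=s_1(\eps)$ and $N$ is large. For $s\geq s_1$ we must make $\mu_W(F)$ small.

The first alternative in the definition of $F$ has probability at most $Cr_*^{1/8}$ for large $N$. Consider any trajectory that shares its first $2N$ collisions with a point satisfying the second. By Lemma~\ref{itin}, at time $N$ it is farther than $\delta$ from all active points. So it is either outside $G_{r_*}$, or in $G_{r_*}$ within $\delta$ of an inactive point. By (\ref{Gr}), such trajectories starting near $W$ have measure at most $Cr_*^{1/8}+C_{r_*}N^d\tau$. Corollary~\ref{ac}, with radius $s_1$, completes the proof of (\ref{fail}).

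If $z\notin F$ and $N$ is large, then time $N$ is good for all trajectories of $W_{2N}(z)$. Take $\eps$ small. By (\ref{cov}), (\ref{fail}) and induction on $k$, the probability that none of the times $N,3N,\dots,(2k-1)N$ is good is at most $2^{-k}s^{-1/16}$.

Finally, apply the argument for (\ref{cov}) to the atoms of $\cG^n$, using around each $z$ the front of radius
\[
c_2\min_{j\leq n}\theta^{-j}m_j(x,-v)\geq c_2r^-(z).
\]
The function $(r^-)^{-1/16}$ has bounded integral over $\cM_q$ by (\ref{Gr}). \qed

\medskip
\noindent{\it Proof of Lemma~\ref{main}.} Fix $r_*,\tau$ as in Lemma~\ref{ret} and $k$ as in Lemma~\ref{chain}. Lemma~\ref{link} assigns a number $U_p$ to each net point that is active or has a $k$-link. Suppose that $p,p'$ are $k$-linked with $j\geq0$. On the set defining the link, compare
\[
U_p,\quad h_n,\quad h_{n+1}\circ T,\quad\dots,\quad h_{n+j}\circ T^j,\quad U_{p'}
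\]
in turn. This gives $|U_p-U_{p'}|^2\leq C\cD_n(q_p)$, where $q_p$ is the center next to $p$. By Lemma~\ref{chain}, the same holds for any two active points at distance at most $R+10$.

Let $p$ be an active point next to $\cM_q$. For $z\in\cM_{q'}$ with $\sigma_n(z)=l$, let $p(z)$ be an active point within $5\delta$ of $T^lz$. Then
\[
|h_n-U_p|\leq\sum_{j<l}|h_{n+j+1}\circ T^{j+1}-h_{n+j}\circ T^j|+|h_{n+l}\circ T^l-U_{p(z)}|+|U_{p(z)}-U_p|.
\]
The second term is estimated by Lemma~\ref{link}. The third is estimated through active points next to the successive balls of the trajectory. Since
\[
\cD_{n+j}(q'')\leq\beta_*^{-j-|q''-q|}\cD_n(q),
\]
the $L^2$ norm of $h_n-U_p$ on $\cM_{q'}\cap\{\sigma_n=l\}$ is at most $C(l+1)^C\beta_*^{-Cl}\cD_n(q)^{1/2}$.

By H\"older's inequality and Lemma~\ref{ret}, the $L^{3/2}$ norm on this set has an extra factor $C\beta^{l/6}$. If $\beta_*$ is close enough to one, the sum over $l$ converges. This bounds $h_n-U_p$ in $L^{3/2}(\cM_{q'})$ by $C\cD_n(q)^{1/2}$. Since $\overline U(q)$ is the mean of $h_n$ over $\cM_q$, the case $q'=q$ allows us to replace $U_p$ by $\overline U(q)$. \qed

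\section{The Convergence in Distribution}\label{conv}

Now let $\omega$ be random. Consider pairs $(\omega,z)$ modulo translations. Let $\sP$ be the law under which $\omega$ has the Palm distribution and $z\in\cM_0$ has law $\mu$. It is invariant under $T$. By (\ref{rev}), the triples $(\omega,q_0,q_1)$ and $(\omega,q_1,q_0)$ have the same law modulo translations.

\begin{lemma}\label{erg}
The map $T$ is ergodic with respect to $\sP$.
\end{lemma}

\proof By Lemma~\ref{itin}, the indicator of an invariant set is approximated by functions of $\omega$ and finitely many $q_i$. Shifting the approximations, we see that it is a function of $\omega$ and the forward itinerary. Likewise, it is a function of $\omega$ and the backward itinerary. By Lemma~\ref{let} it depends only on $\omega$, and it is translation invariant. \qed

\medskip
For a translation invariant function $f(\omega,q,q')$, put $\|f\|^2=\sE\sum_{|q|\leq R}f(\omega,0,q)^2$. For a function $v$ on $\omega$, write $\nabla v(q,q')=v(q')-v(q)$.

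We shall use observables such that either $U$ or $U-\langle q_0,e\rangle$ is bounded and translation invariant, where $e$ is a unit vector. Let $\hat h_n=h_n\circ T^n$. This is the conditional expectation of $U\circ T^n$ given $\omega,y_0,q_0,\dots,q_n$. Put
\[
\cE(U)=\limsup_{N\to\infty}\frac1N\sum_{n<N}\sE(\hat h_{n+1}-\hat h_n)^2 .
\]
By stationarity, $\liminf_n\sE\,\cD_n(0)\leq C\cE(U)$. So Lemma~\ref{main} gives
\begin{equation}\label{poi}
\|\nabla\overline U\|^2\leq C\cE(U),\qquad
\liminf_{n\to\infty}\sE\Big(\int_{\cM_0}|h_n-\overline U(0)|^{3/2}d\mu\Big)^{4/3}\leq C\cE(U).
\end{equation}
In an expectation against $f(q_0,q_1)$ we may replace $U\circ T$ by $h_n\circ T$, for any $n\geq1$. Hence
\begin{equation}\label{drift}
\Big|\sE\Big[f(q_0,q_1)\Big(U\circ T-\frac{\overline U(q_0)+\overline U(q_1)}2\Big)\Big]\Big|\leq C\|f\|\,\cE(U)^{1/2}.
\end{equation}
If $f$ is antisymmetric, it is orthogonal to every symmetric translation invariant function of $(q_0,q_1)$. For translation invariant $U$ we shall also use the identity
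\begin{equation}\label{ener}
\sE(\hat h_{n+1}-\hat h_n)^2=\sE\hat h_{n+1}^2-\sE\hat h_n^2+2\,\sE\,\hat h_n(\hat h_n-\hat h_{n+1}).
\end{equation}

\begin{lemma}\label{max}
For every bounded translation invariant function $v(\omega,q)$,
\[
\sP\Big(\max_{k\leq n}|v(q_k)-v(q_0)|\geq t\Big)\leq C\sqrt n\,\|\nabla v\|/t .
\]
\end{lemma}

\proof We may assume that $t=4$ and $\sqrt n\|\nabla v\|\leq1$. A jump of size at least $2$ occurs in the first $n$ steps with probability at most $n\|\nabla v\|^2$.

For $s\in\{0,1,2,3\}$, put $\psi(q)=(1-{\rm dist}(v(q),s+4\mathbb Z))_+$. Let $\zeta$ be the first $k\geq0$ with $\psi(q_k)=0$. Take $\lambda=1/(2n)$ and $U=(1-\lambda)^\zeta$, which is an observable. If the event in the lemma occurs without a large jump, then $\psi(q_0)\geq1/2$ and $U\geq1/2$ for one of the four values of $s$. So it suffices to bound $\sE\,\psi(q_0)U$.

We have $0\leq\hat h_n\leq1$, and $\hat h_n$ is at least $1-\lambda$ times the conditional mean of $\hat h_{n+1}$. So the last expectation in (\ref{ener}) is at most $\sE(\hat h_n-(1-\lambda)\hat h_{n+1})\leq\lambda$. Thus $\cE(U)\leq2\lambda$.

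Since $\psi(q_0)U=(1-\lambda)\psi(q_0)U\circ T$, stationarity and (\ref{drift}) give
\[
\lambda\,\sE\,\psi(q_0)U\leq\lambda\,\sE\,\psi(q_0)\,U\circ T=\sE(\psi(q_0)-\psi(q_1))\,U\circ T\leq C\|\nabla v\|\sqrt\lambda .
\]
This proves the lemma. \qed

\medskip
\noindent{\it Proof of Theorem~\ref{t1}.} Fix a unit vector $e$. Put $f=\langle q_1-q_0,e\rangle$ and $S_k=\langle q_k-q_0,e\rangle$.

(I) \emph{Uniform bounds.} Let
\[
U=\sum_{k\geq0}\lambda(1-\lambda)^k\langle q_k,e\rangle,\qquad w=U-\langle q_0,e\rangle .
\]
Then $w=(1-\lambda)(f+w\circ T)$. Put $w_n=\hat h_n-\langle q_n,e\rangle$. Expanding the square, we obtain
\[
\sE(\hat h_{n+1}-\hat h_n)^2+2\lambda\,\sE w_n^2\leq\sE w_{n+1}^2-\sE w_n^2+2\,\sE f(w\circ T+f/2).
\]
By (\ref{drift}) and the antisymmetry of $f$, the last term is at most $C\cE(U)^{1/2}$. Averaging over $n$ gives $\cE(U)\leq C$, uniformly in $\lambda$.

Let $\cF_n$ be generated by $\omega$ and the $q_k$ with $k\leq n$. Put $u_\lambda=\sE(w|\cF_0)$ and $D_\lambda=f+u_\lambda\circ T-u_\lambda$. The same expansion for this stationary filtration gives
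\[
\sE D_\lambda^2+2\lambda\,\sE u_\lambda^2\leq2\,\sE f(w\circ T+f/2)\leq C .
\]
In particular, $\sE(D_\lambda|\cF_0)=\lambda u_\lambda/(1-\lambda)\to0$ in $L^2$ as $\lambda\to0$.

Write $u_\lambda=v_\lambda(q_0)+\chi_\lambda$, where $v_\lambda(q)=\overline U(q)-\langle q,e\rangle$. The function $\chi_\lambda$ is the limit of the conditional expectations of $h_n-\overline U(q_0)$ given $\omega,q_{-n},\dots,q_0$. By (\ref{poi}),
\[
\|\nabla v_\lambda\|\leq C,\qquad\sE|\chi_\lambda|^{3/2}\leq C .
\]

(II) \emph{Approximation by a martingale.} Take weak limits $D,g,\chi$ of $D_\lambda,\nabla v_\lambda,\chi_\lambda$ along a sequence $\lambda\to0$. Then $D\in L^2$ is $\cF_1$-measurable, $\sE(D|\cF_0)=0$, and $\chi\in L^{3/2}$. Moreover,
\[
S_k=M_k-\Gamma_k-\chi\circ T^k+\chi,\qquad M_k=\sum_{j<k}D\circ T^j,\qquad\Gamma_k=\sum_{j<k}g(q_j,q_{j+1}).
\]
By Mazur's lemma, $g$ is a norm limit of gradients $\nabla v_i$ of bounded translation invariant functions. Apply Lemma~\ref{max} to $v_j-v_i$ and let $j\to\infty$. Since $v_i$ is bounded,
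\[
\limsup_{n\to\infty}\sP\Big(\max_{k\leq n}|\Gamma_k|\geq\eps\sqrt n\Big)\leq C\|g-\nabla v_i\|/\eps .
\]
The right-hand side is arbitrarily small.

By Lemma~\ref{erg} and the martingale invariance principle \cite[Chapter 4]{HH}, $M_{[nt]}/\sqrt n$ converges to a Brownian motion of variance $\sE D^2$. The hypotheses of that principle follow from the ergodic theorem. So the convergence also holds conditionally on any fixed $\cF_k$.

The expected number of $k\leq n$ with $|\chi\circ T^k|>n^{2/5}$ is at most $Cn^{2/5}$. Hence, with probability tending to one, every $k\leq n$ is within $n^{0.45}$ of a time at which this inequality fails. Over such an interval $S$ changes by at most $Cn^{0.45}$, and $M$ changes by $o(\sqrt n)$ uniformly, in probability. Therefore
\[
\max_{k\leq n}|S_k-M_k|/\sqrt n\to0\quad\text{in probability.}
\]
We apply this to each coordinate vector $e$ and use the vector-valued martingale. It follows that $(q_{[nt]}-q_0)/\sqrt n$ converges to a Brownian motion with a non-random covariance matrix $\Sigma$. The conditional laws given $\cF_k$ converge in probability.

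(III) \emph{Non-degeneracy.} Suppose that $\langle\Sigma e,e\rangle=0$. Let $\Theta$ be an independent uniform angle, which we regard as part of the environment. Put
\[
v(q)=\cos(\sqrt\lambda\langle q,e\rangle+\Theta),\qquad U=\sum_{k\geq0}\lambda(1-\lambda)^kv(q_k).
\]
Translations shift $\Theta$, so $U$ is a stationary observable. By (II), $\sE|U-v(q_0)|\to0$ as $\lambda\to0$.

The conditional mean of $\hat h_n-\hat h_{n+1}$ equals $\lambda(v(q_n)-\hat h_n)/(1-\lambda)$. So (\ref{ener}) gives $\cE(U)=o(\lambda)$, and (\ref{poi}) gives $\|\nabla\overline U\|=o(\sqrt\lambda)$.

Let $[x]$ be the center nearest to $x\in\R^d$, and let $k$ be the integer part of $\lambda^{-1/2}$. Summing $k$ stationary increments, we get $\mathrm E|\overline U([ke])-\overline U([0])|\to0$. But $\overline U-v\to0$ in $L^1$, so this expectation tends to $\mathrm E|\cos(\Theta+1)-\cos\Theta|>0$. This contradiction shows that $\Sigma$ is positive definite.

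(IV) \emph{Continuous time.} By Lemma~\ref{erg}, the time of the $n$-th collision divided by $n$ tends to $\sE\ell_0$ almost surely. At that time the particle is at distance one from $q_n$. This gives the limit $\overline X$, with covariance $\Sigma/\sE\ell_0$.

An absolutely continuous initial law induces, given $\omega$, an absolutely continuous law on $\cM$. By Lemma~\ref{itin}, the latter is approximated in total variation by laws supported on finitely many $\cM_q$, with bounded $\cF_k$-measurable densities. For these the conditional convergence was established in (II). \qed

\section{Appendix}

\noindent{\it Proof of Lemma~\ref{curv}.} First consider two curvatures $B,\widetilde B\geq0$ along the same trajectory. Let $F,\widetilde F$ be the corresponding maps of transversal vectors from step $i$ to step $n$. The evolution rules in Section~\ref{pre} give
\[
F^*(B_n-\widetilde B_n)\widetilde F=B_i-\widetilde B_i .
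\]
By (\ref{exp}), $\|B_n-\widetilde B_n\|\leq C\gamma^{n-i}\|B_i-\widetilde B_i\|$.

Next, regard the new curvature and the area factor after one step as functions of the phase point and the old curvature, projected orthogonally to the velocity. On a neighborhood of radius $c\alpha^2$ of the phase point, they are Lipschitz with constant $C\alpha^{-A}$. They are also bounded by $C$ and $C/\alpha$ respectively, and the area factor is at least $c$. So the Lipschitz bounds extend to points that are farther apart, if we increase $A$. This proves the estimate for $J_i$.

For the curvature, follow the second trajectory up to step $i$ and the first one afterwards, and sum the changes as $i$ varies. \qed

\medskip
\noindent{\it Proof of Lemma~\ref{front}.} For (b), move the end point from $x$ to $x'$ along a segment. The map from $W$ to the end plane is a local diffeomorphism as long as all $\alpha_i>0$. While the $\alpha_i^2$ exceed half of their original values, (\ref{turn}) holds with $\alpha_*/2$. So (\ref{exp}) applies, with $\gamma$ chosen accordingly.

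The line of flight $i$ then moves by at most $C\gamma^{n-i}|x-x'|$. Hence $\alpha_i^2$ changes by at most $Cc_1\rho\gamma^{n-i}$, and the starting point by at most $Cc_1\rho\gamma^n$. For small $c_1$ the continuation never stops, and the conditions on a front hold.

We prove (a) for true and virtual fronts together. The upper bound on the curvature follows from $B\leq1/t$. The lower bound follows from (\ref{turn}) and the convexity of the initial front. The Lipschitz bound follows from Lemma~\ref{curv}, since $\gamma\theta^{-A}<1$.

It remains to estimate the density. Now let $y_0$ be the starting point on the initial disc and $y_{n+1}=x$ the end point. Let $\alpha_0,\alpha_{n+1}\geq c$ be the cosines at the two discs. The trajectory is a critical point of $S(y_0)+\sum_{i=0}^n\ell_i$. The Hessian, on vectors $\xi_i$ tangent to the initial disc and to the spheres, is
\[
\cH(\xi)=\nabla^2S(\xi_0,\xi_0)+\sum_{i=0}^n\frac{|P_i(\xi_{i+1}-\xi_i)|^2}{\ell_i}+\sum_{i=1}^n2\alpha_i|\xi_i|^2,\qquad\xi_{n+1}=0 .
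\]
Here $P_i$ is the projection orthogonal to flight $i$. This form is block tridiagonal. The mixed derivative of $\ell_i$ has determinant $\pm\alpha_i\alpha_{i+1}\ell_i^{1-d}$. Cramer's rule for the corner block of $\cH^{-1}$ gives
\begin{equation}\label{hill}
\varrho(x)={\rm const}\cdot\varrho_0(y_0)\,\frac{\prod_{i=0}^n\alpha_i\alpha_{i+1}\ell_i^{1-d}}{\det\cH}.
\end{equation}

Move $x$ with unit speed, and denote derivatives by dots. Let $d_i\leq C\gamma^{n-i}$ be the transversal displacement at $y_i$. The evolution rules give
\[
|\dot y_i|\leq Cd_i/\alpha_i,\qquad|\dot u_i|\leq C\min(d_i/\alpha_i,\ d_{i+1}),\qquad|\dot\alpha_i|\leq Cd_i/\alpha_i .
\]
So the logarithmic derivative of the product in (\ref{hill}) is at most $C\sum d_i/\alpha_i^2$.

Identify the tangent planes by parallel transport, so that $|\dot\xi_i|\leq|\dot y_i||\xi_i|$. The derivative of $\log\det\cH$ is the mean of $\dot\cH(\xi)$, where $\xi$ is Gaussian with covariance $\cH^{-1}$. Each term of $\cH$ is a non-negative form of rank at most $d$, so its mean is at most $d$. Thus $|\xi_i|^2$ has mean at most $C/\alpha_i$, and $|P_i(\xi_{i+1}-\xi_i)|^2$ has mean at most $C$.

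It follows that the derivative of $P_i(\xi_{i+1}-\xi_i)$ has $L^2$ norm at most $C(d_i\alpha_i^{-3/2}+d_{i+1}\alpha_{i+1}^{-3/2})$. Hence the mean of $\dot\cH(\xi)$ is also at most $C\sum d_i/\alpha_i^2$ in absolute value. Altogether,
\[
|\nabla\log\varrho|\leq\frac{C\gamma^n}{r_0}+C\sum_{i=0}^{n+1}\frac{\gamma^{n-i}}{\alpha_i^2}\leq\frac Cr\sum_{j\geq0}(\gamma/\theta)^j\leq\frac Cr .
\]
\qed

\end{document}
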